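\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem*{nott}{Notation and terminology}
\numberwithin{equation}{section}

\title[Classification of log del Pezzo surfaces]{Classification of log del Pezzo surfaces outside a bounded family}
\author{Claude}
\date{Autonomous unpublished manuscript}

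\begin{document}

\begin{abstract}
A log del Pezzo surface has a tiger if some effective anti-canonical $\Q$-divisor on it is not klt. This holds outside a bounded family, and in particular whenever the index is large. We classify the complex log del Pezzo surfaces with a tiger, with no restriction on the index or the Picard number. Each is built from a pair of one of four explicit types by blow-ups along a single curve, prescribed by convex lattice paths.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a \emph{log del Pezzo surface} we mean a complex projective surface $X$ with klt singularities and ample $-K_X$. Its \emph{index} is the least $a>0$ for which $aK_X$ is Cartier. These surfaces have been classified one index at a time. Index one is classical \cite{HW}, index two is due to Alexeev--Nikulin \cite{AN} and Nakayama \cite{N}, and index three to Fujita--Yasutake \cite{FY}.

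The classifications that allow an unbounded index need another hypothesis, such as a torus action \cite{KKN,HHS}, smoothability \cite{MZ}, or Picard number one. In Picard number one, Keel and McKernan \cite[\S 23]{KeM} described all surfaces outside a bounded family. Lacini \cite{La} completed their list, and Palka and Pe{\l}ka \cite{PP1} are refining it.

In this paper we drop these hypotheses. A \emph{tiger} of $X$ is a prime divisor over $X$ with log discrepancy $\leqslant 0$ for some effective $\Q$-divisor $D\equiv -K_X$. We classify all log del Pezzo surfaces with a tiger. These include all surfaces with $\mld(X)\leqslant 1/13$ \cite{LS}. The others form a bounded family \cite{A}, so every log del Pezzo surface of sufficiently large index is covered.

The classification uses three kinds of data.
\begin{itemize}
\item A \emph{bottom pair} $(Z,E)$, made of a surface and an irreducible curve. It carries a rational number $t_0\leqslant 0$ and has one of four types (Theorem \ref{bottom_thm}):
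\begin{itemize}
\item[{[H]}] cyclic quotients of weighted hypersurfaces $f_0(x,y,z)+sg=0$, where $f_0$ is an ADE polynomial and $E=\{s=0\}$;
\item[{[S]}] $\pr^1$-fibrations with a section $E$ and explicit fibers;
\item[{[B]}] $\pr^1$-fibrations with a bisection $E$ and explicit fibers;
\item[{[G]}] Gorenstein log del Pezzo surfaces with an anti-canonical curve, and their quotients by cyclic groups of order $2,3,4,6$.
\end{itemize}
\item Finitely many \emph{convex lattice paths}. The local type of $(Z,E)$ at a smooth point of $E$ is a primitive vector $(m,d)\in\Z^2$, and a path starts at this vector. An edge from $(m,d)$ to $(m',d')$ prescribes an explicit blow-up (Construction \ref{edge_cons}) and has \emph{slope} $(m-m')/(md'-m'd)$. The slopes must exceed $t_0$ and increase strictly along each path. There is a variant at a node of $E$ (Construction \ref{node_cons}).
\item An \emph{ending}. On the surface $Y$ so obtained we either contract $E$ or keep it, subject to numerical inequalities (Definition \ref{tower_dfn}).
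\end{itemize}
Together these data form a \emph{tower}.

\begin{thm}\label{main_thm}
\begin{enumerate}
\item Every tower over a bottom pair of type {\rm [H], [S], [B]} or {\rm [G]} yields a log del Pezzo surface $X$ on which $E$ is a tiger.
\item Every log del Pezzo surface with a tiger arises in this way.
\item The tower is determined by $X$ and the divisor $E$. If $\mld(X)\leqslant 1/13$, then $E$ can be taken to be a curve of least log discrepancy on the minimal resolution of $X$.
\end{enumerate}
\end{thm}

No general position condition is imposed on the blow-ups. The singularities, the index and the degree of $X$ are read off from the bottom pair and the discrete data (Proposition \ref{inv_prop}). The method also reaches some surfaces without tigers. Towers exist as soon as $\mld(X)\leqslant 1/5$ if we allow $t_0>0$, and for $\mld(X)\leqslant 1/11$ the extra bottom pairs all come from $\pr(3,4,5)$. We do not classify the surfaces without tigers that have $\mld(X)>1/11$.

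The \emph{height} of $X$ is the least intersection number of the reduced exceptional divisor of the minimal resolution with a fiber of a $\pr^1$-fibration. In the course of the classification in Picard number one, Palka conjectured that the height is at most four \cite[\S 1.1]{PP1}. We obtain this bound in every Picard number, outside a bounded family.

\begin{corollary}\label{height_cor}
A log del Pezzo surface with $\mld(X)\leqslant 1/11$ has height at most four.
\end{corollary}

Our strategy descends from that of \cite{N,FY}, where a sequence of adjoint minimal model programs is run on the minimal resolution. The length of that sequence and its local analysis depend on the index. We extract only one divisor $E$, as in the first hunt step of \cite{KeM}, and let its coefficient grow continuously. For a suitable $E$, every pair met on the way is plt apart from ordinary nodes; this is a form of the flush condition of \cite[\S 8]{KeM}. Lifting a local complement in the manner of Shokurov \cite{Sh} then puts each step in a toric chart, and the index plays no further role.

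Several other ingredients have known sources. Extremal contractions of plt surface pairs, and pairs of Picard number one, are studied in \cite{MT,KeM,Pr,La}. The shear in Lemma \ref{edge_lem} is the mutation of \cite{GHK}. Type [H] rests on Pinkham's deformations of cones \cite{Pi}. For $\C^*$-surfaces our paths are close to the combinatorial data of \cite{HHS}.

Section \ref{prelim_section} collects local facts. Section \ref{tower_section} relates log del Pezzo surfaces to towers, defined abstractly. Section \ref{local_section} determines the steps of a tower, and Section \ref{bottom_section} the bottom pairs. Section \ref{struc_section} computes the invariants and proves Corollary \ref{height_cor}.

\begin{nott}
The ground field is $\C$, and we follow \cite{KoM}. We write $A_{Y,B}(F)$ for the log discrepancy of a prime divisor $F$ over $Y$, and omit $B$ if $B=0$. The minimum of $A_X$ is $\mld(X)$; for singular $X$ it is attained on the minimal resolution. A curve and its strict transforms have the same name. On each surface containing $E$ we set
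\[
L_t:=-(K+(1-t)E),\qquad\text{so that}\quad L_t=L_s+(t-s)E.
\]
A fiber of a $\pr^1$-fibration is denoted by $l$, and $e:=(0,1)\in\Z^2$.
\end{nott}

\section{Preliminaries}\label{prelim_section}

\subsection{Admissible pairs}

\begin{definition}
Let $E$ be an irreducible curve on a projective klt surface $Y$. The pair $(Y,E)$ is \emph{admissible} at $p\in E$ if it is plt at $p$, or if $Y$ is smooth at $p$ and $E$ has an ordinary node there. It is \emph{admissible} if this holds at every point of $E$.
\end{definition}

At a plt point $p$, the pair is analytically $(\C^2_{x,y},\{y=0\})/\mu_m$, with $\mu_m$ acting diagonally and freely outside the origin. This is the toric germ of a cone $\langle v,e\rangle$, where $v=(m,d)$ is primitive, $m\geqslant1$, and $E$ corresponds to $e$. We call $v=v_p=(m_p,d_p)$ the \emph{vector} of $p$. The integer $d$ is determined modulo $m$, and we fix a representative. A \emph{transversal} at $p$ is a curve germ $\Gamma$ equal to $\{x=0\}$ in such a chart. For an admissible pair, adjunction gives
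\begin{equation}\label{delta_eq}
\delta:=L_0\cdot E=2-2p_a(E)-\sum_p\Bigl(1-\frac1{m_p}\Bigr),
\qquad L_t\cdot E=\delta+tE^2.
\end{equation}

The next lemma is essentially contained in \cite[\S 8.3]{KeM}.

\begin{lemma}\label{flush_lem}
Suppose that $(Y,E)$ is not admissible at $y\in E$, and let $A>0$.
\begin{enumerate}
\item If $Y$ is singular at $y$, then some curve $F$ of the minimal resolution over $y$ has $A_{Y,E}(F)\leqslant0$. Any such curve satisfies $A_{Y,(1-A)E}(F)\leqslant A$, provided that $A\leqslant1$ or $(Y,E)$ is lc.
\item If $Y$ is smooth at $y$, then $(Y,E)$ is not lc at $y$. If $A\leqslant1/5$, then some divisor $F$ over $y$ satisfies $A_{Y,(1-A)E}(F)\leqslant A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that all exceptional curves $F_j$ have $A_{Y,E}(F_j)>0$. These numbers depend only on the intersection numbers $E\cdot F_j$ on the resolution. Replace $E$ by general transversal branches with the same intersection numbers. The resulting pair is plt, so there is only one branch. Hence $E\cdot\sum F_j=1$ and $(Y,E)$ is plt, a contradiction. For the second claim, $\ord_FE\geqslant A_Y(F)$, with equality in the lc case. Thus
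\[
A_Y(F)-(1-A)\ord_FE\leqslant A\cdot A_Y(F)\leqslant A.
\]

(2) If $E$ has multiplicity at least three, the blow-up of $y$ has log discrepancy at most $3A-1$. Otherwise $E$ has an equation $x^2+(\text{terms of order}\geqslant3)$, and the blow-up with weights $(3,2)$ has log discrepancy at most $6A-1$. Both bounds are negative for $A=0$ and at most $A$ for $A\leqslant1/5$.
\end{proof}

\subsection{Divisors over a toric surface}

Let $(V,B)$ be a toric surface with its boundary. A primitive vector $u$ in the support of the fan gives a toric divisor $D_u$ over $V$, with open orbit $D_u^\circ\simeq\C^*$. Let $q\in D_u^\circ$ and $k\geqslant1$. Blow up $q$, and then $k-1$ more times the point over $q$ on $D_u$. This is the \emph{elimination} of the subscheme $kq\subset D_u$ in the sense of \cite{N,FY}. We denote its last exceptional curve by $D_{u,q,k}$. It is a $(-1)$-curve joining $D_u$ to a chain of $k-1$ curves of self-intersection $-2$. On torus-invariant $\Q$-divisors its order is $k\ord_{D_u}$.

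\begin{lemma}\label{toric_lem}
Let $C$ be a prime divisor over $V$ with center in $B$ and $A_{V,B}(C)\leqslant1$. Then either $C=D_u$ and $A_{V,B}(C)=0$, or $C=D_{u,q,k}$ and $A_{V,B}(C)=1$.
\end{lemma}

\begin{proof}
Take a toric resolution, and blow up the center of $C$ as long as it is a node of the boundary. Either $C$ appears, or its center becomes a point $q\in D_u^\circ$. Continue to blow up the center. While it stays on $D_u$, the new curves have log discrepancy one. If it left $D_u$ before $C$ appeared, it would be a smooth point outside the crepant boundary, and we would have $A_{V,B}(C)\geqslant2$.
\end{proof}

\section{Log del Pezzo surfaces and towers}\label{tower_section}

\begin{definition}\label{tower_dfn}
(1) A birational morphism $f\colon(Y,E)\to(Z,E)$ of admissible pairs is a \emph{modification of slope $t$} if every exceptional curve meets $E$ and $L_t=f^*L_t$.

(2) An admissible pair $(Z,E)$ is a \emph{bottom pair of slope $t_0\in\Q$} in either of two cases:
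\begin{itemize}
\item $E$ is ample and $L_{t_0}\equiv0$;
\item $E$ is relatively ample for a $\pr^1$-fibration $Z\to\pr^1$, and $L_{t_0}$ is numerically a positive multiple of a fiber.
\end{itemize}

(3) A \emph{tower} is a sequence of non-isomorphic modifications
\[
Y=Y_r\xrightarrow{f_r}Y_{r-1}\to\cdots\xrightarrow{f_1}Y_0=Z\qquad(r\geqslant0)
\]
over a bottom pair, with slopes $t_0<t_1<\dots<t_r$, together with one of the following endings. Here $\delta$ and $E^2$ are computed on $Y$.
\begin{itemize}
\item[(a)] We have $\delta>0$, $E^2<0$ and $A:=-\delta/E^2>t_r$. Let $\pi\colon Y\to X$ contract $E$.
\item[(b)] We have $\delta+E^2>0$ and $A:=1>t_r$. Let $\pi\colon Y\to X$ be the identity.
\end{itemize}
\end{definition}

In case (a), the pair $(Y,E)$ is plt by \eqref{delta_eq}, and $E$ spans a $(K_Y+E)$-negative extremal ray. So $X$ exists and is projective and klt. In both cases $L_A=-\pi^*K_X$ and $A=A_X(E)$.

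Set $t_{r+1}:=A$. For $t\in[t_i,t_{i+1}]$, let $\varphi(t):=L_t\cdot E$, computed on $Y_i$. The function $\varphi$ is continuous and piecewise linear on $[t_0,A]$. It is concave, because $E^2$ decreases with $i$.

\begin{thm}\label{converse_thm}
The surface $X$ of a tower is a log del Pezzo surface, and the tower is determined by $(X,E)$. If $t_0\leqslant0$, then $E$ is a tiger.
\end{thm}

\begin{proof}
Let $g_i\colon Y\to Y_i$ be the composition. By induction on $r$,
\begin{equation}\label{sum_eq}
-\pi^*K_X=L_A=g_0^*L_{t_0}+\sum_{i=0}^r(t_{i+1}-t_i)\,g_i^*E.
\end{equation}
Every term is nonnegative on a curve $C\neq E$. If $C$ is extracted by $f_i$, then $g_i^*E\cdot C>0$. If $C$ is a curve on $Z$, then $L_{t_0}$ or $E$ is positive on it. In case (b) we also have $L_A\cdot E>0$. So $-K_X$ is positive on every curve. It is big, since $L_{t_0}+\eta E$ is ample on $Z$ for small $\eta>0$. Hence it is ample.

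By \eqref{sum_eq} there is an effective $D\equiv-K_X$ with $\ord_ED\geqslant A-t_0$. So $E$ is a tiger if $t_0\leqslant0$.

The concave function $\varphi$ is nonnegative at $t_0$ and positive just below $A$, hence positive on $(t_0,A)$. The first paragraph therefore shows that $L_t$ is ample on $Y_i$ whenever $t_i<t\leqslant t_{i+1}$ and $t\neq A$. Thus $t_i$ is the least $t$ for which $L_t$ is nef on $Y_i$. This nef divisor is big exactly when $i\geqslant1$, and then it defines $f_i$. Since $(X,E)$ determines $Y$, it determines the tower.
\end{proof}

\begin{thm}\label{corresp_thm}
Let $X$ be a log del Pezzo surface.
\begin{enumerate}
\item If $X$ has a tiger, then it comes from a tower with $t_0\leqslant0$.
\item If $\mld(X)\leqslant1/5$, then $X$ comes from a tower in which $E$ is a curve of the minimal resolution with $A=\mld(X)$.
\end{enumerate}
In both cases $(Y',E)$ is admissible for every birational morphism $Y\to Y'$ onto a normal projective surface that does not contract $E$.
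\end{thm}

\begin{proof}
\emph{Step 1: the choice of $E$.} We find $E$ such that the extraction $\pi\colon Y\to X$ of $E$ is of Fano type and $(Y,E)$ is admissible. If $E$ lies on $X$, then $Y=X$. Write $A=A_X(E)$, so that $A_X=A_{Y,(1-A)E}$.

In case (1), scale a non-klt anti-canonical $\Q$-divisor to its log canonical threshold and add a general ample $\Q$-divisor. This gives $B\equiv-K_X$ with $(X,B)$ lc and not klt. Among the divisors with $A_{X,B}(E)=0$, choose one with least $A$. The pair $(X,(1-\eta)B)$ is klt and log Fano, and $E$ has log discrepancy $\eta A$ for it. Taking $\eta$ small shows that $Y$ exists and is of Fano type. The pair $(Y,E)$ is lc.

If $(Y,E)$ is not admissible, Lemma \ref{flush_lem} gives another minimizer, which is exceptional over $X$. So we may assume that $E$ is exceptional. Then $(K_Y+E)\cdot E=AE^2<0$. The different on the normalization of $E$ thus has degree less than two, and $E$ has no point with two branches. By \cite[Theorem 4.15]{KoM}, a point that is still not admissible is of dihedral type. That is, its minimal resolution contains a curve $F$ with $A_{Y,E}(F)=0$, and two $(-2)$-curves that meet $F$ and no other exceptional curve over $X$. By Lemma \ref{flush_lem}, $F$ is again a minimizer. On the extraction of $F$, these $(-2)$-curves give two points of coefficient $1/2$ in the different. As the degree is less than two, every point has coefficient less than one, and the pair is plt. We replace $E$ by $F$.

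In case (2), take a curve $E$ of the minimal resolution with $A=\mld(X)$. Then $Y$ is of Fano type. The pair $(Y,E)$ is plt if $\pi(E)$ is a cyclic quotient point or if $E$ is the fork of its dual graph. Otherwise let $F$ be the fork. On the extraction of $E$ and $F$, adjunction gives
\[
A_{Y,E}(F)\,F^2=(K+E+F)\cdot F\geqslant-2+\tfrac12+\tfrac12+1=0.
\]
So $A_X(F)\leqslant A$ by Lemma \ref{flush_lem}, and we replace $E$ by $F$.

\emph{Step 2: admissibility persists.} Let $g\colon Y\to Y'$ be as in the statement. The surface $Y'$ is of Fano type, hence klt. Suppose that $(Y',E)$ is not admissible at $y$. By Step 1, $g$ is not an isomorphism over $y$. The divisor $K_Y+(1-A)E=\pi^*K_X$ is negative on all $g$-exceptional curves. The negativity lemma gives
\begin{equation}\label{strict_eq}
A_X(F)<A_{Y',(1-A)E}(F)\quad\text{for every divisor $F$ with center $y$}.
\end{equation}
In case (2), Lemma \ref{flush_lem} now produces $F$ with $A_X(F)<A$, which is impossible. In case (1), $(X,B)$ is crepant to an lc pair $(Y',B')$ with $B'\geqslant E$. So $(Y',E)$ is lc and $y$ is singular. The curve $F$ of Lemma \ref{flush_lem}(1) has $A_{X,B}(F)=0$, and $A_X(F)<A$ by \eqref{strict_eq}. This contradicts the choice of $E$.

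\emph{Step 3: the tower.} On $Y$, the divisor $L_t$ is ample for $t$ slightly below $A$. Decrease $t$ until it ceases to be ample. As $Y$ is of Fano type, this happens at a rational value, where $L_t$ is semiample. The curves on which it is trivial have positive intersection with $E$. If $L_t$ is big, it therefore defines a birational morphism that does not contract $E$. By Step 2 this is a modification of slope $t$. On its target $L_t$ is ample, and we continue to decrease $t$. After finitely many steps $L_t$ is nef and not big, and we have reached a bottom pair. The conditions of the ending hold by construction.

In case (1), $L_0$ is numerically equivalent to the effective divisor $B'-E$ on $Z$. Since $L_t$ is not pseudo-effective for $t<t_0$, we get $t_0\leqslant0$.
\end{proof}

\section{Local properties}\label{local_section}

\subsection{Elementary modifications}

Let $(Z,E)$ be an admissible pair.

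\begin{construction}\label{edge_cons}
Let $p\in E$ be a plt point with vector $v=(m,d)$. Choose a transversal $\Gamma$ at $p$, and a primitive vector $v'=(m',d')$ with $m'\geqslant1$ and $d'/m'>d/m$. Write
\[
v'-v=cw\quad(c\in\Z_{>0},\ w\text{ primitive}),\qquad h:=\det(v,w)>0.
\]
If $m'>m$, then $w$ lies in the interior of $\langle v,e\rangle$. In that case choose an effective divisor $\Delta=\sum k_jq_j$ on $D_w^\circ$, with distinct points $q_j$ and $h\deg\Delta\leqslant c$. If $m'\leqslant m$, set $\Delta=0$. Put $u:=v'-h(\deg\Delta)w$. Let $Y\to Z$ extract exactly the divisors
\[
D_u\quad(\text{omitted if }u=v)\qquad\text{and}\qquad D_{w,q_j,k_j}.
\]
\end{construction}

\begin{construction}\label{node_cons}
Let $p$ be a node of $E$. Regard the two branches as the toric boundary of $\C^2$. Choose positive integers $h,m,m'$ with $m+m'\leqslant h$ and $\gcd(mm',h)=1$. Let $Y\to Z$ extract the toric divisors of $(m,h-m)$ and $(h-m',m')$, which may coincide.
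\end{construction}

We call these morphisms \emph{elementary}.

\begin{lemma}\label{edge_lem}
\begin{enumerate}
\item Construction \ref{edge_cons} is a modification of slope
\[
t=\frac{m-m'}{md'-m'd}.
\]
The point of $E$ over $p$ has vector $v'$, and $E^2$ drops by $d'/m'-d/m$. The other singular points over $p$ are the toric point of $\langle v,u\rangle$, if $u\neq v$, and points of type $A_{k_j-1}$.
\item Construction \ref{node_cons} is a modification of slope $1/h$. The two points of $E$ over $p$ have vectors $(m,h)$ and $(m',h)$, and $E^2$ drops by $h/m+h/m'$. If there are two exceptional curves, they meet at the toric point of the cone spanned by their vectors.
\end{enumerate}
In both cases the toric point outside $E$ has index $h$.
\end{lemma}

\begin{proof}
(1) Let $k=\deg\Delta$. The shear $\tau(x)=x+k\det(x,w)w$ maps $u$ to $v'$, so $u$ is primitive. Take a toric resolution that contains the ray $u$, and also $w$ if $k>0$, and eliminate $\Delta$. The curves to be contracted form the chain between $v$ and $u$, the chains $A_{k_j-1}$, and the chain between $u$ and $e$.

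In the last chain, the elimination has lowered $D_w^2$ by $k$ and changed nothing else. Applying $\tau$ to the rays from $u$ to $w$ has the same effect. So this chain together with $E$ has the weighted graph of a toric resolution of $\langle v',e\rangle$. Hence all the chains contract to cyclic quotient points of a projective surface $Y$, and the new point of $E$ is plt with vector $v'$. The change in $E^2$ is the same as for the toric extraction of $D_{v'}$. Every extracted curve meets $E$ on $Y$.

Let $\lambda$ be the linear form with $\lambda(v)=\lambda(v')=1$. Then $\lambda(e)=t$ and $\lambda(w)=0$. Since $(1-t)E=(E+\Gamma)-(\Gamma+tE)$, Lemma \ref{toric_lem} gives
\begin{equation}\label{lambda_eq}
A_{Z,(1-t)E}(D_u)=\lambda(u),\qquad A_{Z,(1-t)E}(D_{w,q,k})=1+k\lambda(w).
\end{equation}
Both numbers equal one, so $L_t$ is a pull-back.

(2) The extraction is toric, and both divisors have order $h$ on $E$. All assertions follow from the fan.

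In both cases, the segment joining the generators of the cone has lattice distance $h$ from the origin. This gives the index.
\end{proof}

\subsection{Classification of modifications}

\begin{lemma}\label{form_lem}
Let $(Y,E)$ be plt, and let $f\colon Y\to V$ be a projective morphism that embeds $E$. Suppose that $L_0$ is $f$-ample, and let $p\in E$. Then there is a rational $2$-form $\omega$ on $Y$ with the following properties near $f^{-1}(f(p))$. It has no zeros, it has a simple pole along $E$, and its residue on $E$ has a simple pole at $p$.
\end{lemma}

\begin{proof}
Consider the quotient $\sO_Y(-K_Y-E)/\sO_Y(-K_Y-2E)$. In a chart $\C^2/\mu_m$ it is spanned by the elements $x^j\partial_x\wedge y\partial_y$ with $j\equiv1\pmod m$. So it is the sheaf of vector fields on $E$ that vanish at the singular points of $Y$. Since $-K_Y-2E=K_Y+2L_0$, Kawamata--Viehweg vanishing gives $R^1f_*\sO_Y(-K_Y-2E)=0$. Thus a vector field with a simple zero at $p$ lifts to a section of $-K_Y-E$ near the fiber. Its inverse is $\omega$.
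\end{proof}

\begin{thm}\label{local_thm}
Let $f\colon Y\to Z$ be a modification of slope $t$ which is not an isomorphism over $p$. If $p$ is a node of $E$, assume that $t>0$. Then $f$ is elementary over $p$.
\end{thm}

\begin{proof}
Every exceptional curve $C$ satisfies $A_{Z,(1-t)E}(C)=1$, that is,
\[
A_{Z,E}(C)=1-t\ord_CE.
\]

Let $p$ be a node. By Lemma \ref{toric_lem}, $C$ is toric, and its vector has coordinate sum $1/t$. Only the two outermost such curves can meet $E$. This is Construction \ref{node_cons}.

Let $p$ be a plt point. Then $E$ is smooth over $p$, so $(Y,E)$ is plt there. We claim that there is a transversal $\Gamma$ with $A_{Z,E+\Gamma}(C)\leqslant1$ for all exceptional curves $C$ over $p$. If $t\geqslant0$, any transversal will do. If $t<0$, then $L_0=L_t-tE$ is $f$-ample, and Lemma \ref{form_lem} gives a form $\omega$. In a chart at $p\in Z$ we have $\omega=dx\wedge dy/(gy)$. Here $g$ is holomorphic, has the weight of $x$, and $g(x,0)$ has a simple zero. So $\Gamma=\{g=0\}$ is a transversal, and $\omega$ has divisor $-E-\Gamma$ near $p$. Hence $A_{Z,E+\Gamma}(C)=1+\ord_C\omega\leqslant1$, as claimed.

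By Lemma \ref{toric_lem}, each $C$ is of the form $D_u$ or $D_{w,q,k}$, with $u$ or $w$ in the interior of $\langle v,e\rangle$. Let $\lambda$ be the linear form with $\lambda(v)=1$ and $\lambda(e)=t$. By \eqref{lambda_eq}, $\lambda(u)=1$ in the first case and $\lambda(w)=0$ in the second. So all curves of the second kind have the same $w$, namely the primitive vector in $\ker\lambda$ with $\det(v,w)>0$. They occur only if $t<0$. All curves of the first kind have $u\in v+\Z_{>0}w$.

On a common resolution, $E$ and the exceptional curves over $p$ form a tree. Of two curves $D_u$, one separates the other from $E$ in this tree. The same holds for two curves $D_{w,q,k}$ with the same $q$. But every exceptional curve meets $E$ on $Y$. So there is at most one curve $D_u$, and the curves $D_{w,q_j,k_j}$ have distinct points $q_j$. Put $u=v$ if there is no curve of the first kind. Then $f$ is Construction \ref{edge_cons} with $\Delta=\sum k_jq_j$ and $v'=u+\det(v,w)(\deg\Delta)w$.
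\end{proof}

The assumption at nodes holds in every tower. Indeed, if $t_0<0$, then on $Z$ either $\delta=-t_0E^2>0$, or $(1-t_0)E\cdot l=2$ and $E$ is a section. In both cases $E$ is smooth on $Z$, hence on every $Y_i$. If $t_0\geqslant0$, all steps have positive slope. So all steps of all towers are elementary, and the successive vectors over a point of $E$ form the paths of the introduction.

\section{Classification of bottom pairs}\label{bottom_section}

To \emph{replace} a fiber by some divisors over it means to extract them and to contract all other components of the fiber.

\begin{thm}\label{bottom_thm}
The bottom pairs $(Z,E)$ of slope $t_0\leqslant0$ are exactly the following.

\smallskip
\noindent{\bf [H]} Choose a $\Q$-divisor $D=-\sum(d_p/m_p)\,p$ on $\pr^1$, with coefficients in lowest terms, such that $\deg D>0$ and $\delta=2-\sum(1-1/m_p)>0$. The cone
\[
V_0=\Spec\bigoplus_{j\geqslant0}H^0(\pr^1,\lfloor jD\rfloor)
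\]
is klt. Write its index one cover as $\{f_0(x,y,z)=0\}$, with $f_0$ linear or of type ADE. Here $x,y,z$ are homogeneous of positive rational degree and are eigenvectors of the covering group $G$. Let $s$ be an invariant variable of degree one. Choose any polynomial $g(x,y,z,s)$ such that $f=f_0+sg$ is homogeneous and $G$-semi-invariant, and set
\[
Z=\Proj\bigl(\C[x,y,z,s]/(f)\bigr)^G,\qquad E=\{s=0\}.
\]
The vectors are $(m_p,d_p)$, and we have $E^2=\deg D$ and $t_0=-\delta/\deg D$.

\smallskip
\noindent{\bf [S]} Start with a Hirzebruch surface and any section $E$. For finitely many fibers $l$, choose a germ $\Gamma$ of a section disjoint from $E$. This gives a toric chart with $E=D_e$, $l=D_{(1,0)}$ and $\Gamma=D_v$, where $v=(0,-1)$. Choose any primitive $v'=(m',d')$ with $m'\geqslant1$, choose $\Delta$ as in Construction \ref{edge_cons}, and replace $l$ by the divisors listed there. The new point of $E$ has vector $v'$, and $E^2$ drops by $d'/m'$. We require $\delta>E^2$ at the end. Here $t_0=-1$.

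\smallskip
\noindent{\bf [B]} Start with $\F_0$ or $\F_1$ and a smooth rational bisection $E$. Replace finitely many fibers transversal to $E$ as in {\rm(i)}, and each of the two tangent fibers as in {\rm(ii)} or {\rm(iii)}. For a tangent fiber $l$, first blow up twice along $E$ to obtain a fiber $l+2N+l'$, where $N$ meets $E$.
\begin{itemize}
\item[(i)] The branches of $E$ give a toric chart with rays $e$, $(1,0)$, $-e$. Use the one or two divisors of primitive vectors $(m,d)$ and $(m,-d')$, where $m\geqslant1$ and $d+d'\geqslant0$. The two points of $E$ have vectors $(m,d)$ and $(m,d')$.
\item[(ii)] Use the monomial divisor with coprime orders $m\geqslant1$ on $N$ and $d\geqslant0$ on $E$. The vector is $(m,d)$.
\item[(iii)] Fix $k\geqslant0$. Use one or both of the two monomial divisors that have order $k$ on $N$ and order one on $l$, respectively $l'$. The vector is $(2k+1,-2)$ for one divisor and $(2k+1,-1)$ for both.
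\end{itemize}
We require $\delta>0$. Here $E^2=-\sum d_p/m_p$ and $t_0=0$.

\smallskip
\noindent{\bf [G]} Let $S$ be a Gorenstein log del Pezzo surface, and let $E_S\in|-K_S|$ be an irreducible curve in its smooth locus. Either $(Z,E)=(S,E_S)$, with $E_S$ smooth or nodal, or $(Z,E)=(S,E_S)/G$. In the second case $E_S$ is smooth, $G$ is cyclic of order $2$, $3$, $4$ or $6$ and acts freely outside a finite set, and $E\simeq\pr^1$. Here $t_0=0$.
\end{thm}

For a bottom pair with a fibration, $(1-t_0)E\cdot l=2$. So $t_0\leqslant0$ forces $t_0=-1$ or $t_0=0$, and the proof splits into four cases.

\subsection{The case $L_{t_0}\equiv0$ with $t_0<0$}

Here $\delta>0$, so $E\simeq\pr^1$ and the pair is plt. Let $R=\bigoplus_{j\geqslant0}H^0(Z,jE)$, and let $s\in R_1$ define $E$. The toric charts show that
\[
\sO_Z(jE)/\sO_Z((j-1)E)\simeq\sO_E(\lfloor jD\rfloor),
\]
compatibly with products, where $D=E|_E$ is as in [H]. By Kawamata--Viehweg vanishing, $H^1(Z,jE)=0$ for $j\geqslant-1$. Hence $V_0$ is the divisor $\{s=0\}$ in $V=\Spec R$. It is klt because $\delta>0$ \cite{Pi}.

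As $K_Z$ is proportional to $E$, the divisor $K_V$ is $\Q$-Cartier. By inversion of adjunction \cite[Theorem 5.50]{KoM}, $(V,V_0)$ is plt. Its index one cover $(\tilde V,\tilde V_0)$ is plt and graded, so $\tilde V_0$ is normal and Gorenstein. The threefold $V$ is smooth along $V_0\setminus\{0\}$, so the cover is \'etale there. The covering group acts faithfully on a generator of the canonical module. Therefore $\tilde V_0$ is the index one cover of $V_0$. Lift $x,y,z$ to homogeneous eigenvectors on $\tilde V$. Together with $s$ they generate its coordinate ring, with a single relation $f_0+sg$. This is type [H].

Conversely, let $f$ be as in [H] and put $\tilde V=\{f=0\}$. This cone is normal, since its Cartier divisor $\tilde V_0$ is, and $(\tilde V,\tilde V_0)$ is plt by inversion of adjunction. The group $G$ acts freely on $\tilde V_0\setminus\{0\}$, hence freely in codimension one on $\tilde V$. So the quotient $(V,V_0)$ is plt. The map $V\setminus\{0\}\to Z$ is a Seifert $\C^*$-bundle whose multiple fibers are those of $V_0\setminus\{0\}\to\pr^1$. It follows that $(Z,E)$ is plt with $E|_E=D$, and that $K_Z$ is proportional to the ample divisor $E$.

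\subsection{The case of a section}

Here $t_0=-1$, and $L_0=L_{-1}+E$ is relatively ample. Fix a fiber and a parameter $z$ at its image. Take $\omega$ from Lemma \ref{form_lem}. Besides $E$, it has exactly one horizontal pole, a section $\Gamma$. Choose a rational function $y$ with horizontal divisor $E-\Gamma$. Then $\omega$ is a function of the base times $dz\wedge dy/y$. By the condition on the residue, this function has a simple pole. The functions $z,y$ thus define a local $\pr^1$-bundle with toric boundary $E+\Gamma+l$, for which all components of the given fiber have log discrepancy at most one.

Since $K_Z+2E$ is relatively trivial, it is crepant to $K+2E+bl$ on this bundle for some $b\in\Q$. The log discrepancies of that pair are given by \eqref{lambda_eq}, with $\lambda(v)=1$ and $\lambda(1,0)=1-b$. The last two paragraphs of the proof of Theorem \ref{local_thm} now apply without change, and show that the fiber is as in [S]. The local bundles at the finitely many degenerate fibers glue with the rest of $Z$ to a Hirzebruch surface. Finally $L_{-1}\equiv(\delta-E^2)l$.

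Conversely, the proof of Lemma \ref{edge_lem} applies with $v=(0,-1)$. It shows that a pair of type [S] is plt with the stated invariants, and that all fiber components meet $E$ and are $L_{-1}$-trivial.

\subsection{The case of a bisection}\label{bisection_section}

Here $L_0\equiv(\delta/2)l$ with $\delta>0$. So $E\simeq\pr^1$ and the pair is plt. Contract the minimal resolution of $Z$ onto a surface $\F_n$ over the base. As $K_Z+E$ is relatively trivial, we obtain a crepant plt pair $(\F_n,E+\sum b_l\,l)$ with $b_l\geqslant0$. Thus $E$ is a smooth rational bisection of $\F_n$. By the genus formula, $n\leqslant1$ and $E^2=4$ there.

Fix a fiber $l$ with coefficient $b$, and blow up twice if it is tangent to $E$. The boundary is now snc, and its vertical coefficients are less than one. A component of the fiber of $Z$ has log discrepancy one. So it has log discrepancy zero for the reduced boundary, and it is monomial.

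If $l$ is transversal, the vectors of the components have first coordinate $m=1/(1-b)$. Only the two outermost can meet $E$. This is (i).

If $l$ is tangent, let $\beta=1-2b>0$ be the log discrepancy of $N$. The curves $l,l'$ have log discrepancy $(1+\beta)/2>1/2$. A divisor as in (ii) has log discrepancy $m\beta$. If such components occur, the one nearest to $E$ separates all others from $E$, so it is the only component. Any other component has orders $k\geqslant0$ on $N$ and $j\geqslant1$ on $l$ or $l'$, with
\[
k\beta+j(1+\beta)/2=1.
\]
This forces $j=1$ and $(2k+1)\beta=1$, which is (iii).

Conversely, given the divisors, these equations determine a coefficient $b\geqslant0$ for which the pair on $\F_n$ is plt and the divisors have log discrepancy one. So $(Z,E)$ is plt and $L_0$ is relatively trivial. All fiber components meet $E$. The vectors in (i) and (ii) are read from the fan. In (iii), the chain contracted onto $E$ has self-intersections $(-k-1,-2)$ or $(-2k-1)$. Thus $E^2$ drops by $(d+d')/m$ at a transversal fiber and by $2+d_p/m_p$ at a tangent fiber. This gives the formula for $E^2$.

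\subsection{The case $L_0\equiv0$}

Here $\delta=0$. Suppose that $p_a(E)=1$. By \eqref{delta_eq}, $E$ lies in the smooth locus. Since $H^1(Z,K_Z)=0$, a nonzero section of $\omega_E$ lifts to $K_Z+E$. So $K_Z+E\sim0$, and $Z$ is Gorenstein.

Otherwise $E\simeq\pr^1$. Let $(S,E_S)$ be the cyclic cover defined by the torsion class $K_Z+E$, with group $G$. It is plt, $K_S+E_S\sim0$, and $E_S$ is ample. So $E_S$ is a connected elliptic curve in the smooth locus, and $S$ is a Gorenstein log del Pezzo surface. The cyclic group $G$ acts faithfully on $E_S$ with rational quotient. Hence it has a fixed point there, and its order is $2$, $3$, $4$ or $6$. The converse holds because the quotient map is \'etale in codimension one. This proves Theorem \ref{bottom_thm}.\qed

\subsection{Quotients of type {\rm[G]}, and small positive slopes}

The quotients in [G] can be described without reference to group actions.

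\begin{proposition}\label{five_prop}
A pair of type {\rm[G]} with $E\simeq\pr^1$ is obtained by a modification of slope zero from one of the following plt pairs $(Z',E)$ with $K_{Z'}+E\equiv0$.
\begin{enumerate}
\item A pair constructed as in {\rm[B]}, but with $\delta=0$.
\item A Gorenstein surface of Picard number one with singularities
\[
3A_2,\quad 4A_2,\quad A_1+2A_3,\quad 2A_1+2A_3\quad\text{or}\quad A_1+A_2+A_5,
\]
exactly three of which lie on $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Run a $K_Z$-MMP to a Mori fiber space $Z'$. It is crepant for $K_Z+E$, and $E$ is ample. So $Z\to Z'$ is a modification of slope zero. If $Z'$ fibers over a curve, the argument of Section \ref{bisection_section} gives (1).

Suppose that $\rho(Z')=1$, and write $(Z',E)=(S,E_S)/G$. Let $U=S\setminus E_S$. Since $S$ is a rational homology manifold with $b_1=b_3=0$, we have $H^1(U,\C)=0$, and $H^2(U,\C)$ surjects onto $H^1(E_S,\C)$. A faithful character $\psi$ of $G$ occurs in $H^1(E_S,\C)$, and it occurs twice if $|G|=2$.

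Let $\nu$ be the number of non-free orbits in $U$. The $\psi$-part of the direct image of $\C_U$ on $Z'\setminus E$ is a local system of rank one outside $\nu$ points, with zero stalks at those points. As $U$ is affine, the multiplicity of $\psi$ in $H^2(U,\C)$ is
\[
\chi_{\rm top}(Z'\setminus E)-\nu=1-\nu.
\]
Hence $\nu=0$ and $|G|\geqslant3$. The orders of the singular points on $E$ are $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$.

Let $\gamma\neq1$ in $G$ act on the tangent bundle of $E_S$ by $\zeta$. It has $|1-\zeta|^2$ fixed points on $E_S$, and no others. At each of them the normal eigenvalue $\zeta'$ has the same order as $\zeta$, so $\zeta'=\zeta^{\pm1}$. The holomorphic Lefschetz formula on the minimal resolution of $S$ reads
\[
\sum\frac1{(1-\zeta)(1-\zeta')}=1.
\]
Each term has absolute value $|1-\zeta|^{-2}$. So each term is positive, and $\zeta'=\zeta^{-1}$. Thus $Z'$ is Gorenstein.

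The ranks of its singular points add up to $9-K_{Z'}^2\leqslant8$. The product of $K_{Z'}^2$ and their discriminants is a square, because the Picard lattice of the resolution is unimodular. Only the five listed configurations remain.
\end{proof}

We use the following result of Liu and Shokurov \cite[Theorems 1.1 and 3.1]{LS}. \emph{Let $(Z,bE)$ be a projective klt surface pair with $E$ a curve, $K_Z+bE\equiv0$ and $b>10/11$. Then $b=12/13$, and the pair has a crepant birational morphism onto $\pr(3,4,5)$ with the curve $E=\{x^3y+y^2z+z^2x=0\}$.} This last pair $(\pr(3,4,5),E)$ is plt. Its vectors are $(3,1)$, $(4,1)$, $(5,3)$, and $E^2=1$ on the minimal resolution.

\begin{proposition}\label{gap_prop}
A bottom pair with $0<t_0<1/11$ has $t_0=1/13$. It is obtained from $(\pr(3,4,5),E)$ by a modification of slope $1/13$.
\end{proposition}

\begin{proof}
The equation $(1-t_0)E\cdot l=2$ has no integral solution. So $E$ is ample and $L_{t_0}\equiv0$, and the quoted result applies.
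\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
By Lemma \ref{edge_lem} and Theorems \ref{local_thm} and \ref{bottom_thm}, the towers of the introduction are exactly those of Definition \ref{tower_dfn} with $t_0\leqslant0$. Here the edges of all paths are performed in order of increasing slope. Part (1) and the uniqueness in (3) are Theorem \ref{converse_thm}. Part (2) is Theorem \ref{corresp_thm}(1). If $\mld(X)\leqslant1/13$, the tower of Theorem \ref{corresp_thm}(2) has $t_0<A\leqslant1/13$. So $t_0\leqslant0$ by Proposition \ref{gap_prop}.
\end{proof}

\section{Structure properties}\label{struc_section}

\begin{proposition}\label{inv_prop}
Let $X$ come from a tower, and let $(m_p,d_p)$ be the vectors on $Y$.
\begin{enumerate}
\item The singular points of $X$ outside $\pi(E)$ are those of $Z\setminus E$ and those listed in Lemma \ref{edge_lem}. With ending {\rm(a)}, $\pi(E)$ is the point obtained by contracting $E$ and the chains of the cones $\langle(m_p,d_p),e\rangle$. With ending {\rm(b)}, these cones give the singular points on $E$.
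\item The index of $X$ is the least common multiple of the following integers: the local indices of $Z\setminus E$; the numbers $h$ of the elementary modifications that create a toric point outside $E$; and the denominators of $A$ and of all $(1-Ad_p)/m_p$.
\item $K_X^2=2\int_{t_0}^A\varphi(t)\,dt$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) All centers lie on $E$, so a point outside $E$ is never modified again.

(2) At a rational singularity, $aK$ is Cartier if and only if all discrepancies lie in $\frac1a\Z$. Over the cone $\langle(m_p,d_p),e\rangle$, the log discrepancies of $X$ are the values of a linear form. This form equals $A$ at $e$ and $(1-Ad_p)/m_p$ at $(1,0)$. The rest follows from (1) and Lemma \ref{edge_lem}.

(3) The function $L_t^2$, computed on $Y_i$ for $t\in[t_i,t_{i+1}]$, is continuous. It vanishes at $t_0$ and has derivative $2\varphi$.
\end{proof}

So for every sufficiently large $a$, the log del Pezzo surfaces of index $a$ are exactly the surfaces of the towers over [H], [S], [B] and [G] for which the number in (2) equals $a$.

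\begin{example}
(1) Take the cone $\pr(1,1,6)$, of type [H], with $E^2=6$ and $t_0=-1/3$. Use edges $(1,0)\to(1,k_p)$, of slope zero, with $\sum k_p=12$. Then $E^2=-6$ and $A=1/3$. We recover the type $[6;4,12]_0$ of \cite{FY}.

(2) Take a quotient of type [G] with $|G|=2$ and $K_S^2=2$. Then $E^2=1$, and $E$ has four points with vector $(2,1)$. At each of them use the edge $(2,1)\to(1,k+1)$, of slope $1/(2k+1)$, where $k\geqslant1$. We get $E^2=-(4k+1)$, $A=2/(4k+1)$ and
\[
K_X^2=\frac{2}{(2k+1)(4k+1)}.
\]
These are the invariants of the series of hypersurfaces of degree $8k+4$ in $\pr(2,2k+1,2k+1,4k+1)$ found by Johnson and Koll\'ar \cite{JK}.
\end{example}

For the last proof we quote one more result, a form of the theorem of Miyanishi and Tsunoda \cite{MT} proved in \cite{PP2}; see \cite[\S 1.1]{PP1}. \emph{Let $(Z',E)$ be plt, with $Z'$ singular of Picard number one and $-(K_{Z'}+E)$ ample. Let $D'$ be the reduced exceptional divisor of the minimal resolution. Then this resolution has a $\pr^1$-fibration with $l\cdot(E+D')\leqslant2$.}

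\begin{proof}[Proof of Corollary \ref{height_cor}]
Let $\tilde X$ be the minimal resolution of $X$, with reduced exceptional divisor $D$. Take the tower of Theorem \ref{corresp_thm}(2); it has $t_0<1/11$. If the bottom pair has a fibration, then $l\cdot D=l\cdot E\leqslant2$.

Otherwise contract $Z$ to a Mori fiber space $Z'$. The pair $(Z',E)$ is admissible, with $E$ ample and $L_{t_0}\equiv0$. If $Z'$ fibers over a curve, then again $l\cdot D\leqslant2$. So let $\rho(Z')=1$. Let $W$ be the minimal resolution of $Z'$, with reduced exceptional divisor $D'$. Then $\tilde X$ dominates $W$, and the push-forward of $D$ is at most $E+D'$. It suffices to find a fibration on $W$ with $l\cdot(E+D')\leqslant4$.

It also suffices to find a birational morphism $W\to\pr^2$ that maps $E+D'$ onto a curve of degree at most four and does not contract $E$. Indeed, some point of $E\subset\pr^2$ is blown up in $\tilde X$, and the lines through it give $l\cdot D\leqslant3+1$. This settles the case $Z'=\pr^2$. The quoted result settles the other cases with $t_0<0$.

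Suppose that $t_0\geqslant0$ and $E$ is smooth. By Propositions \ref{five_prop} and \ref{gap_prop}, $E$ meets exactly three curves $T_1,T_2,T_3$ of $D'$. They are ends of chains, and $E^2\in\{1,0,-1\}$ on $W$.
\begin{itemize}
\item If $E^2=1$, then $|E|$ maps $E+D'$ onto four lines in $\pr^2$.
\item If $E^2=0$, take $l=E$.
\item If $E^2=-1$, the $T_i$ are $(-2)$-curves. Take $l=T_1+2E+T_2$, for which $l\cdot(E+D')\leqslant1+1+2$.
\end{itemize}

It remains to treat a nodal $E$. Then $Z'$ is Gorenstein and $E\sim-K_W$, so we need $l\cdot D'\leqslant2$. Let $\theta$ run over the fundamental cycles of the singular points.

If $K_W^2\geqslant3$, take any fibration. The Hodge index theorem gives $\sum(l\cdot\theta)^2\leqslant8/K_W^2<3$, which suffices.

Let $K_W^2\leqslant2$. By the Hodge index theorem, a class $l$ with $l^2=0$ and $-K_W\cdot l=2$ is nonnegative on all $(-1)$-curves. So it is a fiber class as soon as it is nonnegative on the $(-2)$-curves. For $K_W^2=2$ take $l=-K_W-\theta$; then $l\cdot D'\leqslant-\theta^2=2$.

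For $K_W^2=1$, the anti-canonical pencil gives an elliptic surface of Euler number $12$. The curve $E$ contributes one, and a singular point of rank $n$ contributes at least $n+1$. The ranks add up to eight, so there are at most three singular points, and one of them has rank at least three. Over this point choose a cycle $\vartheta$ as follows. For $A_n$ its coefficients are $(1,2,\dots,2,1)$, and for $D_n$ they are $(2,\dots,2,1,1)$. For $E_6$, $E_7$, $E_8$ it is the weight $\varpi_1+\varpi_6$, $\varpi_6$, $\varpi_1$ in Bourbaki's numbering. In each case $\vartheta^2=-4$, $\vartheta$ is nonpositive on the $(-2)$-curves, and $-\vartheta\cdot D'\leqslant2$. Take $l=-2K_W-\vartheta$.
\end{proof}

\end{document}
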